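\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\h}{{\sf h}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{{\mathbf\Delta}}
\newcommand{\Test}{{\rm Test}(\X)}
\newcommand{\TestV}{{\rm TestV}(\X)}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
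\newtheorem{definition}[theorem]{Definition}

\title{From almost everywhere curvature bounds to triangle comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A non-collapsed $\RCD$ space is shown to be an Alexandrov space with curvature at least $\kappa$ if and only if its sectional curvature is at least $\kappa$ almost everywhere. The reason is that, on any $\RCD(K,\infty)$ space, the Ricci bound gives a sign to the part of the sectional curvature that is invisible almost everywhere. We also show that, in dimension four and higher, the curvature tensor need not be a measure.
\end{abstract}

\tableofcontents

\section{Introduction}

The `volume cone implies metric cone' theorem of De Philippis and Gigli \cite{DG16} starts from an identity between volumes, turns it into an almost everywhere identity for a Hessian, and ends with an isometry. It is the basis of the theory of non-collapsed $\RCD$ spaces \cite{DG18}. It also illustrates a general question: which properties of the distance of an $\RCD$ space can be recovered from differential information known only almost everywhere?

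In smooth geometry the basic result of this kind is Toponogov's theorem, which derives triangle comparison from a lower bound on the sectional curvature. The spaces satisfying triangle comparison, that is the Alexandrov spaces, are $\RCD$ when they have finite dimension \cite{Pet11,ZZ}. Gigli \cite{Gi19} defined a distributional Riemann tensor $\cR$ on every $\RCD$ space and conjectured that a lower bound on its sectional curvatures characterises the Alexandrov spaces. A proof of this conjecture is given in a recent preprint of OpenAI \cite{OAI}.

A distributional bound is much more than an almost everywhere one. It contains a sign condition on the curvature concentrated on negligible sets, and so it can be checked only if these sets are understood. Earlier results that go from pointwise bounds to triangle comparison have a similar limitation. They concern dimension two \cite{LS}, stratified spaces \cite{BKMR}, or completions of geodesic spaces \cite{Pet16}, where geodesics can avoid the singular set.

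We prove that no information on negligible sets is needed. For test vector fields $V,Z,W$ the function $\la\nabla_VZ,W\ra$ agrees with Sobolev functions on the pieces of a countable partition of the space. The classical formula for the Riemann tensor can therefore be evaluated almost everywhere. We call the result $\Rm$ (Definition \ref{def:rm}), and we say that the sectional curvature is at least $\kappa$ almost everywhere if
\begin{equation}\label{eq:ae}
\Rm(U,V,V,U)\geq\kappa|U\wedge V|^2\quad\mm\text{-a.e.},\qquad\text{for all test vector fields }U,V.
\end{equation}

\begin{theorem}\label{thm:main}
Let $n\geq2$, $K,\kappa\in\R$, and let $(\X,\sfd,\cH^n)$ be an $\RCD(K,n)$ space with full support. Then $(\X,\sfd)$ is an Alexandrov space with curvature at least $\kappa$ if and only if its sectional curvature is at least $\kappa$ almost everywhere.
\end{theorem}

On open sets where the space is smooth, $\Rm$ is the usual curvature tensor. So we get a removable singularity theorem.

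\begin{corollary}\label{cor:rem}
Let $(\X,\sfd,\cH^n)$ be as above. Assume that an open subset of full measure is locally isometric to a smooth Riemannian manifold with sectional curvature at least $\kappa$. Then $(\X,\sfd)$ is an Alexandrov space with curvature at least $\kappa$.
\end{corollary}

No relation between $K$ and $\kappa$ is assumed. In particular, the optimal curvature bound of an Alexandrov space is determined almost everywhere. The singular set in Corollary \ref{cor:rem} may contain hypersurfaces or fractals, it may disconnect the space, and its Hausdorff dimension may be $n$. The Ricci bound cannot be dropped, as a flat cone of angle larger than $2\pi$ shows.

Theorem \ref{thm:main} rests on the following statement, which holds for any reference measure and in any dimension.

\begin{theorem}\label{thm:key}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space, $U,V$ test vector fields and $\xi\in L^1(\mm)$. The following are equivalent:
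\begin{itemize}
\item[i)] $\Rm(U,V,V,U)\geq\xi$ $\mm$-a.e.;
\item[ii)] $\cR(U,V,V,U)(\eta)\geq\int\eta\xi\,\d\mm$ for every non-negative test function $\eta$.
\end{itemize}
\end{theorem}

It is tempting to think that $\cR$ is a measure with density $\Rm$, so that only the sign of its singular part is at stake. This is false in general.

\begin{theorem}\label{thm:ex}
Let $n\geq4$.
\begin{itemize}
\item[1)] Every closed Riemannian $n$-manifold $(M,g)$ with $\Ric>K$ carries smooth metrics $g_j\to g$ in $C^1$ with $\Ric_{g_j}>K$ and $\int_M|\Rm_{g_j}|\,\d{\rm vol}_{g_j}\to\infty$.
\item[2)] There is a $C^1$ metric on $S^n$, smooth away from one point and a $C^1$ limit of smooth metrics with positive Ricci curvature, such that $\cR(U,V,V,U)$ is not a measure for some test vector fields $U,V$.
\end{itemize}
\end{theorem}

Thus Petrunin's $L^1$ curvature estimate under a lower sectional bound \cite{Pet09}, and the curvature measure that Lebedeva and Petrunin construct on smoothable Alexandrov spaces \cite{LP}, have no counterpart for the full tensor under a lower Ricci bound, even without collapse. Theorem \ref{thm:ex} says nothing about the $L^1$ norm of the Ricci tensor, which was bounded in the non-collapsed K\"ahler case by Jiang and Liu \cite{JL}.

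The proof of Theorem \ref{thm:main} combines Theorem \ref{thm:key} with the main result of \cite{OAI}, which we quote and do not reprove. This is why we obtain triangle comparison only when $\mm=\cH^n$. Theorems \ref{thm:key} and \ref{thm:ex} do not depend on \cite{OAI}.

\bigskip

We now describe the proof of Theorem \ref{thm:key}. If curvature concentrates along a hypersurface with normal $\nu$, it is the Kulkarni--Nomizu product of $\nu\otimes\nu$ with a symmetric tensor $A$ on $\nu^\perp$. Its Ricci tensor restricted to $\nu^\perp$ is a positive multiple of $A$, so a Ricci bound gives a sign to every sectional curvature. The theorem of De Philippis and Rindler \cite{DR} suggests that any singular curvature measure has this form. That theorem cannot be applied here: $\cR$ is not known to be a measure, and there need not be frames on the set where it concentrates.

Instead we use that $\cR(U,V,V,U)$ is a second order expression in the Gram matrix of $U,V$, whose Laplacian is a measure with non-negative singular part. We spread this singular part, with constant density $\lambda$, over a set of measure of order $1/\lambda$, and leave the Gram matrix unchanged elsewhere. This is a form of the obstacle decomposition, or partial balayage. Its $L^1$ estimate goes back to Brezis and Strauss \cite{BS}. It was recently used for weak type bounds on Riesz transforms by Ouyang, Spector and Stockdale and by Chen, Jiang, Li and Li, see \cite{CJLL}. Our main observation is that the indicator of the exceptional set is then close to $\Delta f_\lambda/\lambda$ for a suitable function $f_\lambda$. The curvature in that set is therefore computed by integrals of the form
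\[
\frac1\lambda\int\Delta f_\lambda\,\Hess f_\lambda(Z,Z)\,\d\mm,
\]
and an integration by parts turns these into integrals of squares.

Theorem \ref{thm:ex} follows from the convexity theorem of Kirchheim and Kristensen \cite{KK}, in the way they derive Ornstein's non-inequalities from it.

\section{Preliminaries}\label{se:prel}

We use the calculus of \cite{Gi18} on an $\RCD(K,\infty)$ space $(\X,\sfd,\mm)$. We write $\h_t$ for the heat flow, $Zf:=\la Z,\nabla f\ra$, and $\|\cdot\|_p$ for the norm of $L^p(\mm)$. The measure $\mm$ is omitted from integrals. Test functions and test vector fields are
\[
\begin{split}
\Test&:=\{f\in D(\Delta)\cap L^\infty:\ |\nabla f|\in L^\infty,\ \Delta f\in W^{1,2}\},\\
\TestV&:=\Big\{\sum_{i=1}^kf_i\nabla a_i:\ f_i,a_i\in\Test\Big\}.
\end{split}
\]
Test functions form an algebra, and $\h_t(L^2\cap L^\infty)\subset\Test$ for $t>0$. A test vector field $Z$ is in $L^2\cap L^\infty$, and $\nabla Z,\dv Z\in L^2$. We write $f\in D(\bd)$ if $f\in W^{1,2}$ and there is a finite signed measure $\bd f$ with $\int\varphi\,\d\bd f=-\int\la\nabla f,\nabla\varphi\ra$ for all Lipschitz $\varphi$ with bounded support.

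The following facts are in Sections 3.3--3.6 of \cite{Gi18}, which build on \cite{Sa}.
\begin{itemize}
\item[a)] If $g\in D(\Delta)$, then $\|\Hess g\|_2^2\leq\|\Delta g\|_2^2+|K|\|\nabla g\|_2^2$. If $g$ is also Lipschitz and $Z\in\TestV$, then $|\nabla g|^2,Zg\in W^{1,2}\cap L^\infty$, with
\[
\d|\nabla g|^2=2\Hess g(\nabla g,\cdot),\qquad \d(Zg)=\Hess g(Z,\cdot)+\la\nabla_\cdot Z,\nabla g\ra.
\]
\item[b)] If $Z\in\TestV$, or if $Z$ is the gradient of a test function, then $|Z|^2\in D(\bd)$ and the singular part of $\bd|Z|^2$ is non-negative. By polarization $\la Z,W\ra\in D(\bd)\cap L^\infty$ for $Z,W\in\TestV$.
\item[c)] Identify vector fields and $1$-forms. Let $H^{1,2}_{\rm H}$ be the completion of $\TestV$ for the norm whose square is $\|T\|_2^2+\|\dv T\|_2^2+\|\d T\|_2^2$. Its elements have a covariant derivative in $L^2$, and the symmetric bilinear form
\[
\mathcal B(T,T'):=\int\dv T\,\dv T'+\la\d T,\d T'\ra-\la\nabla T,\nabla T'\ra-K\la T,T'\ra
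\]
is non-negative on it. Mollification and cut-off show that $H^{1,2}_{\rm H}$ contains $\nabla g$ for $g\in D(\Delta)$ and $\psi Z$ for $\psi\in W^{1,2}\cap L^\infty$, $Z\in\TestV$, with the usual Leibniz rules.
\end{itemize}

We need two consequences. The identity $g=\h_tg-\int_0^t\h_s\Delta g\,\d s$ and the bound $\|\nabla\h_s\varphi\|_\infty\leq Cs^{-1/2}\|\varphi\|_\infty$ for $s\leq1$ \cite{AGS} give
\begin{equation}\label{eq:landau}
\|\nabla g\|_\infty\leq C(K)\big(t^{-1/2}\|g\|_\infty+t^{1/2}\|\Delta g\|_\infty\big),\qquad t\in(0,1].
\end{equation}
Next, the Laplacian is local on Borel sets:
\begin{equation}\label{eq:loc}
g\in D(\Delta)\text{ Lipschitz}\qquad\Longrightarrow\qquad\Delta g=0\quad\text{a.e.\ on }\{g=0\}.
\end{equation}
To see this, put $\zeta_t:=(1-|\nabla g|^2/t^2)^+$. By a), $|\nabla\zeta_t||\nabla g|\leq2|\Hess g|\,1_{\{0<|\nabla g|<t\}}$. Hence $\int\eta\zeta_t\Delta g\to0$ as $t\downarrow0$ for every Lipschitz $\eta$ with bounded support. So $\Delta g=0$ a.e.\ on $\{\nabla g=0\}$, which contains $\{g=0\}$ up to a null set.

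For $U,V,Z,W\in\TestV$ put
\[
Q:=\la\nabla_UZ,\nabla_VW\ra-\la\nabla_VZ,\nabla_UW\ra-\la\nabla_{[U,V]}Z,W\ra\in L^1.
\]
The distributional curvature of \cite{Gi19} is
\begin{equation}\label{eq:dist}
\cR(U,V,Z,W)(\varphi):=\int-\la\nabla_VZ,W\ra\dv(\varphi U)+\la\nabla_UZ,W\ra\dv(\varphi V)+\varphi Q,
\end{equation}
for $\varphi\in\Test$. The formula makes sense for all $\varphi\in W^{1,2}\cap L^\infty$. Approximating $\varphi$ by $\h_t\varphi$, we see that inequality ii) of Theorem \ref{thm:key} extends to the non-negative functions in this class.

\begin{theorem}[\cite{OAI}, conjectured in \cite{Gi19}]\label{thm:oai}
Let $n\geq2$ and $\kappa\in\R$. A complete separable metric space $(\X,\sfd)$ is an $n$-dimensional Alexandrov space with curvature at least $\kappa$ if and only if $(\X,\sfd,\cH^n)$ is an $\RCD((n-1)\kappa,n)$ space with full support and
\[
\cR(U,V,V,U)(\eta)\geq\kappa\int\eta|U\wedge V|^2\,\d\cH^n
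\]
for all $U,V\in\TestV$ and all non-negative $\eta\in\Test$.
\end{theorem}

\section{Main argument}

The following convention is in force in this section.

\begin{assumption}
$(\X,\sfd,\mm)$ is an $\RCD(K,\infty)$ space with full support. The parameter $\lambda$ runs over the positive integers, and the symbols $o(\cdot)$, $O(\cdot)$ refer to $\lambda\to\infty$.
\end{assumption}

\subsection{Spreading a singular Laplacian: effect on the function}

\begin{proposition}\label{prop:obs}
Let $f\in D(\bd)\cap L^\infty$ and write $\bd f=\rho\mm+\mu$ with $\mu\perp\mm$. There are Lipschitz functions $f_\lambda\in D(\Delta)$ with $\|f_\lambda\|_\infty\leq\|f\|_\infty$ such that, putting
\[
w_\lambda:=f_\lambda-f,\qquad\Omega^\pm_\lambda:=\{\pm w_\lambda>0\},\qquad\Omega_\lambda:=\Omega^+_\lambda\cup\Omega^-_\lambda,
\]
the following holds.
\begin{itemize}
\item[i)] $\Delta f_\lambda=w_\lambda+\sigma_\lambda$, where $|\sigma_\lambda|\leq\lambda$, $\sigma_\lambda=\pm\lambda$ on $\Omega^\pm_\lambda$, and $\sigma_\lambda=\rho$ outside $\Omega_\lambda$.
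\item[ii)] $f_\lambda\to f$ in $W^{1,2}$ and $\|\nabla f_\lambda\|_\infty=O(\sqrt\lambda)$.
\item[iii)] $\lambda\mm(\Omega^\pm_\lambda)\to\mu^\pm(\X)$, $\ \lambda^{-1}\|\sigma_\lambda\|_2^2\to|\mu|(\X)$ and $\varlimsup\lambda^{-1}\|\Hess f_\lambda\|_2^2\leq|\mu|(\X)$.
\item[iv)] $F_\lambda(f):=\varlimsup_{t\downarrow0}\frac1t\int_{\{|w_\lambda|<t\}}|\nabla w_\lambda|^2\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
Approximation by Lipschitz functions with bounded support and values in $[0,1]$ gives
\begin{equation}\label{eq:star}
\mp\int\la\nabla f,\nabla\varphi\ra\leq\mu^\pm(\X)\pm\int\varphi\rho\qquad\text{for }\varphi\in W^{1,2},\ 0\leq\varphi\leq1.
\end{equation}

\noindent{\bf Step 1: construction.} Fix $\lambda$. Let $\beta_\eps(s):=\max\{-1,\min\{s/\eps,1\}\}$ and let $B_\eps$ be its primitive vanishing at $0$. The functional
\[
w\mapsto\int\tfrac12|\nabla(f+w)|^2+\tfrac12w^2+\lambda B_\eps(w)
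\]
has a unique minimizer $w^\eps$ in $W^{1,2}$. Truncating $f+w^\eps$ does not increase the functional, so $\|f+w^\eps\|_\infty\leq\|f\|_\infty$. With $\sigma^\eps:=\lambda\beta_\eps(w^\eps)$, the pair $(w,\sigma)=(w^\eps,\sigma^\eps)$ solves
\begin{equation}\label{eq:el}
\int\la\nabla w,\nabla\varphi\ra+(w+\sigma)\varphi=-\int\la\nabla f,\nabla\varphi\ra\qquad\forall\varphi\in W^{1,2}.
\end{equation}
Take $\varphi=\min\{(w^\eps)^\pm/t,1\}$, use \eqref{eq:star} and let $t\downarrow0$. This gives $\|\sigma^\eps\|_1\leq|\bd f|(\X)$.

Put $a:=\beta_\eps(w^\eps)$ and $b:=\beta_\delta(w^\delta)$. Then $a$ is a subgradient of $|\cdot|$ at $w^\eps-\eps a$, and $b$ is one at $w^\delta-\delta b$. By monotonicity,
\[
(a-b)(w^\eps-w^\delta)\geq(a-b)(\eps a-\delta b)\geq-(\eps+\delta)|a|.
\]
Subtracting the two equations \eqref{eq:el} we get $\|w^\eps-w^\delta\|^2_{W^{1,2}}\leq(\eps+\delta)|\bd f|(\X)$. Thus $w^\eps$ has a limit $w_\lambda$ in $W^{1,2}$ as $\eps\downarrow0$. Along a subsequence $w^\eps\to w_\lambda$ a.e., and $\sigma^\eps$ has a weak limit $\sigma_\lambda$ in $L^2$. The pair $(w_\lambda,\sigma_\lambda)$ solves \eqref{eq:el}, and
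\[
|\sigma_\lambda|\leq\lambda,\qquad\sigma_\lambda=\pm\lambda\text{ on }\Omega^\pm_\lambda,\qquad\|\sigma_\lambda\|_1\leq|\bd f|(\X).
\]
So $f_\lambda:=f+w_\lambda$ belongs to $D(\Delta)$ and $\Delta f_\lambda=w_\lambda+\sigma_\lambda$. The gradient bound in ii) is \eqref{eq:landau} with $t=1/\lambda$.

\noindent{\bf Step 2: convergence.} Taking $\varphi=w_\lambda$ in \eqref{eq:el} gives
\[
\|w_\lambda\|_{W^{1,2}}^2+\lambda\|w_\lambda\|_1=-\int\la\nabla f,\nabla w_\lambda\ra.
\]
Hence $w_\lambda$ is bounded in $W^{1,2}$ and tends to $0$ in $L^1$. It therefore tends to $0$ weakly in $W^{1,2}$, and then strongly by the same identity.

\noindent{\bf Step 3: the exceptional sets.} Let $F^\pm_\lambda:=\varlimsup_{t\downarrow0}\frac1t\int_{\{0<\pm w_\lambda<t\}}|\nabla w_\lambda|^2$, so that $F_\lambda(f)\leq F^+_\lambda+F^-_\lambda$. Testing \eqref{eq:el} with $\min\{w_\lambda^\pm/t,1\}$ gives
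\[
F^\pm_\lambda+\lambda\mm(\Omega^\pm_\lambda)\leq\mu^\pm(\X)+\int_{\Omega^\pm_\lambda}|\rho|.
\]
In particular $\mm(\Omega_\lambda)\to0$, and so
\begin{equation}\label{eq:up}
\varlimsup_{\lambda\to\infty}\big(F^\pm_\lambda+\lambda\mm(\Omega^\pm_\lambda)\big)\leq\mu^\pm(\X).
\end{equation}
By \eqref{eq:loc}, $\sigma_\lambda=\sigma_{\lambda'}$ a.e.\ outside $\Omega_\lambda\cup\Omega_{\lambda'}$. So there is one function $s$ with $\sigma_\lambda=s$ outside $\Omega_\lambda$ for every $\lambda$, and $s\in L^1$ by Fatou's lemma. By Step 2, $\sigma_\lambda\mm\to\bd f$ in duality with Lipschitz functions with bounded support. Hence, in the same duality,
\[
\lambda\big(1_{\Omega^+_\lambda}-1_{\Omega^-_\lambda}\big)\mm\ \longrightarrow\ (\rho-s)\mm+\mu.
\]
Lower semicontinuity of the total variation gives $\|\rho-s\|_1+|\mu|(\X)\leq\varliminf\lambda\mm(\Omega_\lambda)$. Together with \eqref{eq:up} this shows that $s=\rho$, $F^\pm_\lambda\to0$ and $\lambda\mm(\Omega^\pm_\lambda)\to\mu^\pm(\X)$.

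Finally,
\[
\lambda^{-1}\|\sigma_\lambda\|_2^2=\lambda\mm(\Omega_\lambda)+\int_{\X\setminus\Omega_\lambda}\frac{\rho^2}\lambda.
\]
The last integral tends to $0$ by dominated convergence, because $|\rho|\leq\lambda$ outside $\Omega_\lambda$. The bound on the Hessian follows from a).
\end{proof}

\subsection{Spreading a singular Laplacian: effect on the Hessian}

The next estimate is the source of the sign in Theorem \ref{thm:key}.

\begin{proposition}\label{prop:sign}
Let $f,f_\lambda,\sigma_\lambda$ be as in Proposition \ref{prop:obs}, $Z\in\TestV$ and $\eta\in\Test$. Then
\[
\int\eta\,\sigma_\lambda\Hess f_\lambda(Z,Z)=\int\eta\,|\Hess f_\lambda(Z,\cdot)|^2+o(\lambda).
\]
\end{proposition}

\begin{proof}
Write $g:=f_\lambda$. Call a sequence of functions or tensors \emph{small} if its $L^2$ norm is $o(\sqrt\lambda)$. The norms $\|\Delta g\|_2$ and $\|\Hess g\|_2$ are $O(\sqrt\lambda)$, and $|\nabla g|$ is small. The functions $|\nabla g|/\sqrt\lambda$ are uniformly bounded and tend to $0$ in $L^2$. By dominated convergence,
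\begin{equation}\label{eq:small}
G\,|\nabla g|\ \text{ is small for every fixed }G\in L^2.
\end{equation}

Put $\psi:=\eta\,Zg\in W^{1,2}\cap L^\infty$ and $T:=\psi Z\in H^{1,2}_{\rm H}$. We have $|\psi|\leq C|\nabla g|$. By a) and \eqref{eq:small},
\begin{equation}\label{eq:dpsi}
\d\psi=\eta\Hess g(Z,\cdot)+\text{small},
\end{equation}
and
\begin{equation}\label{eq:dT}
\dv T=Z\psi+\text{small},\qquad\d T=\d\psi\wedge Z+\text{small},\qquad\nabla T=\d\psi\otimes Z+\text{small}.
\end{equation}
In $\mathcal B(T,T)$ the leading terms cancel pointwise, since
\[
(Z\psi)^2+|\d\psi\wedge Z|^2=|\d\psi|^2|Z|^2.
\]
As $\|\d\psi\|_2=O(\sqrt\lambda)$ and $T$ is small, we get $\mathcal B(T,T)=o(\lambda)$. On the other hand $\mathcal B(\nabla g,\nabla g)=O(\lambda)$. The form $\mathcal B$ is non-negative, so the Cauchy--Schwarz inequality gives $\mathcal B(\nabla g,T)=o(\lambda)$, that is,
\[
\int\Delta g\,\dv T=\int\la\Hess g,\nabla T\ra+o(\lambda).
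\]
Inserting \eqref{eq:dT} and \eqref{eq:dpsi}, we obtain the claim with $\Delta g$ in place of $\sigma_\lambda$. Their difference $w_\lambda$ tends to $0$ in $L^2$, which concludes the proof.
\end{proof}

\subsection{The curvature at almost every point}

Let $\mathcal D$ be the class of Borel functions $\varphi$ for which there are $\varphi_j\in W^{1,2}$, $j\in\mathbb N$, such that the sets $\{\varphi=\varphi_j\}$ cover $\X$ up to a null set. By locality of the differential, we can define $\d\varphi:=\d\varphi_j$ a.e.\ on $\{\varphi=\varphi_j\}$. The Leibniz and chain rules hold in $\mathcal D$.

If $f\in D(\bd)\cap L^\infty$ and $Z\in\TestV$, then $Zf=Zf_\lambda$ a.e.\ outside $\Omega_\lambda$. By a), it follows that $Zf\in\mathcal D$.

For $Z=\sum_if_i\nabla a_i$ and $V,W\in\TestV$, the function
\[
\omega_Z(V,W):=\la\nabla_VZ,W\ra-\la\nabla_WZ,V\ra=\sum_i(Vf_i)(Wa_i)-(Wf_i)(Va_i)
\]
belongs to $W^{1,2}$. Compatibility of $\nabla$ with the metric gives the Koszul formula
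\begin{equation}\label{eq:koszul}
\begin{split}
2\la\nabla_VZ,W\ra={}&V\la Z,W\ra+W\la Z,V\ra-Z\la V,W\ra\\
&+\omega_Z(V,W)-\omega_W(V,Z)-\omega_V(W,Z).
\end{split}
\end{equation}
By b), we conclude that $\la\nabla_VZ,W\ra\in\mathcal D$.

\begin{definition}\label{def:rm}
For $U,V,Z,W\in\TestV$, and with $Q$ as in \eqref{eq:dist}, we put
\[
\Rm(U,V,Z,W):=U\la\nabla_VZ,W\ra-V\la\nabla_UZ,W\ra+Q.
\]
\end{definition}

This function is defined $\mm$-a.e., and it is $\R$-multilinear and local in its four arguments.

\begin{lemma}\label{le:smooth}
Let $O\subset\X$ be an open set on which $(\X,\sfd,\mm)$ is locally isomorphic to a smooth Riemannian manifold with its volume measure. Then $\Rm$ agrees a.e.\ on $O$ with the Riemannian curvature tensor. Moreover $\cR(U,V,Z,W)(\varphi)=\int\varphi\,\Rm(U,V,Z,W)$ for $\varphi\in C_c^\infty(O)$.
\end{lemma}

\begin{proof}
Gradient, Laplacian, Hessian and covariant derivative are local, so on $O$ they are the classical ones. By elliptic regularity, test functions are in $W^{3,2}_{\rm loc}(O)$. Hence test vector fields are bounded and in $W^{2,2}_{\rm loc}(O)$, and $\la\nabla_VZ,W\ra\in W^{1,1}_{\rm loc}(O)$. By locality, the weak differential of this function is its differential in $\mathcal D$. So Definition \ref{def:rm} is the classical formula, and \eqref{eq:dist} can be integrated by parts.
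\end{proof}

From now until the end of Section \ref{se:up} we fix $U,V\in\TestV$ and write
\[
R:=\Rm(U,V,V,U),\qquad\cR(\varphi):=\cR(U,V,V,U)(\varphi).
\]
Let $h$ be the Gram matrix of $U,V$, so that $h_{11}=|U|^2$, $h_{12}=\la U,V\ra$ and $h_{22}=|V|^2$. By \eqref{eq:koszul} there are $\alpha_0,\beta_0\in W^{1,2}$ such that, putting
\[
\alpha[k]:=\tfrac12Uk_{22}+\alpha_0,\qquad\beta[k]:=Uk_{12}-\tfrac12Vk_{11}+\beta_0
\]
for a symmetric matrix $k$ of Sobolev functions, we have $\la\nabla_VV,U\ra=\alpha[h]$ and $\la\nabla_UV,U\ra=\beta[h]$.

If the entries of $k$ are Lipschitz and in $D(\Delta)$, then $\alpha[k],\beta[k]\in W^{1,2}$, and we define
\[
R[k]:=U\alpha[k]-V\beta[k]+Q\in L^1.
\]
We record three properties. By locality,
\begin{equation}\label{eq:R1}
R[k]=R\qquad\text{a.e.\ on }\{k=h\}.
\end{equation}
By a),
\begin{equation}\label{eq:R2}
R[k]=\tfrac12\Hess k_{22}(U,U)-\Hess k_{12}(U,V)+\tfrac12\Hess k_{11}(V,V)+r[k],
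\end{equation}
where $k\mapsto r[k]$ is affine and continuous from $W^{1,2}$ to $L^1$. Integrating by parts and comparing with \eqref{eq:dist}, for $\varphi\in W^{1,2}\cap L^\infty$ we have
\begin{equation}\label{eq:R3}
\Big|\cR(\varphi)-\int\varphi R[k]\Big|\leq C\int|\nabla(k-h)|\Big(|\nabla\varphi|+|\varphi|\big(|\dv U|+|\dv V|\big)\Big),
\end{equation}
with $C$ depending only on $\|U\|_\infty$ and $\|V\|_\infty$.

\subsection{Distributional bounds imply pointwise bounds}

\begin{proof}[Proof of ii) $\Rightarrow$ i) in Theorem \ref{thm:key}]
Apply Proposition \ref{prop:obs} to each $h_{ij}$ and put
\[
k_{ij}:=(h_{ij})_\lambda,\qquad w:=\sum_{i,j}|k_{ij}-h_{ij}|,\qquad E_\lambda:=\{w=0\}.
\]
Let $\eta$ be Lipschitz, with bounded support and values in $[0,1]$. Use ii) and \eqref{eq:R3} with $\varphi:=\eta(1-w/t)^+$.

As $t\downarrow0$ we have $\varphi\to\eta1_{E_\lambda}$, and $\nabla(k-h)=0$ a.e.\ on $E_\lambda$. So the only term on the right of \eqref{eq:R3} that can survive in the limit is the one in which the derivative falls on $w/t$. It is bounded by
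\[
\frac Ct\sum_{i,j}\int_{\{|k_{ij}-h_{ij}|<t\}}|\nabla(k_{ij}-h_{ij})|^2.
\]
Recalling \eqref{eq:R1}, we obtain
\[
\int_{E_\lambda}\eta(R-\xi)\geq-C\sum_{i,j}F_\lambda(h_{ij}).
\]
The constant does not depend on $\eta$ or $\lambda$, and $R$ is integrable on $E_\lambda$. Letting $\eta$ approximate the indicator of $\{R<\xi\}$, we get $\int_{E_\lambda}(R-\xi)^-\leq C\sum_{i,j}F_\lambda(h_{ij})$. As $\lambda\to\infty$, the right hand side and $\mm(\X\setminus E_\lambda)$ tend to $0$. Hence $R\geq\xi$ a.e.
\end{proof}

\subsection{Pointwise bounds imply distributional bounds}\label{se:up}

\begin{proof}[Proof of i) $\Rightarrow$ ii) in Theorem \ref{thm:key}]
Fix a non-negative $\eta\in\Test$ and $\eps\in(0,1)$. The constants $C$ below may depend on $U,V,\eta$, but not on $\eps$ or $\lambda$. We let $\lambda\to\infty$ with $\eps$ fixed.

\noindent{\bf Step 1: reduction to one scalar function.} Let $\mu_{ij}$ be the singular part of $\bd h_{ij}$. Put $f:=h_{11}+h_{22}$ and $\nu:=\mu_{11}+\mu_{22}$. Applying b) to the constant linear combinations of $U$ and $V$, we see that $\nu\geq0$ and $\mu_{ij}=P_{ij}\nu$, where $P$ is a Borel field of positive semidefinite matrices with trace $1$.

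Approximate the entries of $P^{1/2}$ in $L^2(\nu)$ by Lipschitz functions with bounded support and values in $[-1,1]$, and apply the heat flow for a short time. This produces test functions $b_{ia}$, $i,a\in\{1,2\}$, with $|b_{ia}|\leq1$ and such that
\[
M_{ij}:=\sum_ab_{ia}b_{ja}\qquad\text{satisfies}\qquad\sum_{i,j}\int|P_{ij}-M_{ij}|\,\d\nu\leq\eps.
\]
The functions $e_{ij}:=h_{ij}-M_{ij}f$ are bounded. By the Leibniz rule they belong to $D(\bd)$, and the singular part of $\bd e_{ij}$ is $(P_{ij}-M_{ij})\nu$. Its mass is at most $\eps$.

Apply Proposition \ref{prop:obs} to $f$ and to each $e_{ij}$, and put
\[
k_{ij}:=M_{ij}f_\lambda+(e_{ij})_\lambda.
\]
These functions are Lipschitz, belong to $D(\Delta)$, and converge to $h_{ij}$ in $W^{1,2}$. By \eqref{eq:R3},
\begin{equation}\label{eq:lim}
\cR(\eta)=\lim_{\lambda\to\infty}\int\eta R[k].
\end{equation}
Define the test vector fields $Z_a:=b_{2a}U-b_{1a}V$. From \eqref{eq:R2} and the Leibniz rule for the Hessian we get
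\begin{equation}\label{eq:split}
R[k]=\frac12\sum_a\Hess f_\lambda(Z_a,Z_a)+S_\lambda+r_\lambda.
\end{equation}
Here $S_\lambda$ collects the Hessians of the $(e_{ij})_\lambda$, so Proposition \ref{prop:obs} gives
\begin{equation}\label{eq:S}
\|S_\lambda\|_2^2\leq C\lambda(\eps+o(1)).
\end{equation}
The remainder $r_\lambda$ consists of $r[k]$ and of terms involving $\d M_{ij}\otimes\d f_\lambda$ and $f_\lambda\Hess M_{ij}$. It converges in $L^1$.

Let $\sigma_\lambda$ and $\Omega^\pm_\lambda$ be the objects associated with $f$, and put $\theta_\lambda:=\sigma_\lambda/\lambda$. Then
\[
|\theta_\lambda|\leq1,\qquad\theta_\lambda=1\text{ on }\Omega^+_\lambda,\qquad\lambda\|\theta_\lambda\|_2^2\to\nu(\X).
\]
We split the integral in \eqref{eq:lim} with the weights $\theta_\lambda$ and $1-\theta_\lambda$.

\noindent{\bf Step 2: the weight $\theta_\lambda$.} Since $\eta\geq0$, Proposition \ref{prop:sign} gives
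\[
\varliminf_{\lambda\to\infty}\int\eta\,\theta_\lambda\Hess f_\lambda(Z_a,Z_a)\geq0.
\]
By \eqref{eq:S} and the Cauchy--Schwarz inequality, $\int\eta|\theta_\lambda S_\lambda|\leq C\sqrt\eps+o(1)$. Also $\int\eta|\theta_\lambda r_\lambda|\to0$, because $r_\lambda$ converges in $L^1$ while $\theta_\lambda$ is bounded and tends to $0$ in $L^2$. Thus
\begin{equation}\label{eq:first}
\varliminf_{\lambda\to\infty}\int\eta\,\theta_\lambda R[k]\geq-C\sqrt\eps.
\end{equation}

\noindent{\bf Step 3: the weight $1-\theta_\lambda$.} Let $N_\lambda$ be the union of $\Omega^-_\lambda$ and of the sets $\{(e_{ij})_\lambda\neq e_{ij}\}$. As $\nu\geq0$, Proposition \ref{prop:obs} gives $\lambda\mm(N_\lambda)\leq C\eps+o(1)$. The first two terms on the right of \eqref{eq:split} have $L^2$ norm at most $(C+o(1))\sqrt\lambda$. Therefore
\[
\int_{N_\lambda}|R[k]-\xi|\leq C\sqrt\eps+o(1).
\]
Outside $N_\lambda$ we have
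\[
(1-\theta_\lambda)(R[k]-\xi)\geq0\qquad\text{a.e.}
\]
Indeed, on $\Omega^+_\lambda$ the first factor vanishes. Outside $N_\lambda\cup\Omega^+_\lambda$ we have $k=h$, so $R[k]=R\geq\xi$ by \eqref{eq:R1} and i). Since $0\leq1-\theta_\lambda\leq2$ and $\int\eta\theta_\lambda\xi\to0$, it follows that
\begin{equation}\label{eq:second}
\varliminf_{\lambda\to\infty}\int\eta(1-\theta_\lambda)R[k]\geq\int\eta\xi-C\sqrt\eps.
\end{equation}
Add \eqref{eq:first} and \eqref{eq:second}, recall \eqref{eq:lim}, and let $\eps\downarrow0$.
\end{proof}

\subsection{The Ricci bound and the end of the proof}

Theorem \ref{thm:oai} requires the Ricci bound $(n-1)\kappa$. We show that it is automatic.

\begin{proposition}\label{prop:ric}
Let $(\X,\sfd,\cH^n)$ be an $\RCD(K,n)$ space satisfying \eqref{eq:ae}. Then it is an $\RCD((n-1)\kappa,n)$ space.
\end{proposition}

\begin{proof}
The tangent module has dimension $n$ \cite{DG18}. Hence $\tr\Hess g=\Delta g$ for test functions $g$ \cite{Han}, and by approximation for all $g\in D(\Delta)$.

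Let $f\in\Test$, $V:=\nabla f$, $H:=\Hess f$ and $q:=\frac12|V|^2$. Let $\rho$ be the density of the absolutely continuous part of $\bd q$. Up to a null set, $\X$ is covered by countably many bounded Borel sets $A$ on each of which the gradients $U_1,\dots,U_n$ of $n$ test functions form a basis. We work on one such $A$. Multiplying by a test cut-off function equal to $1$ near $A$, we may treat $V$ and the $U_j$ as test vector fields.

Apply Proposition \ref{prop:obs} to $q$. Outside $\Omega_\lambda$ we have $\nabla_VV=\nabla q=\nabla q_\lambda$. There, Definition \ref{def:rm} gives
\[
\begin{split}
\Rm(U_j,V,V,U_k)={}&\Hess q_\lambda(U_j,U_k)-\la H(U_j,\cdot),H(U_k,\cdot)\ra\\
&-\Big[V\big(H(U_j,U_k)\big)-H(\nabla_VU_j,U_k)-H(U_j,\nabla_VU_k)\Big].
\end{split}
\]
Contract with the inverse $G^{jk}$ of the matrix $G_{jk}:=\la U_j,U_k\ra$. We have $VG_{jk}=\la\nabla_VU_j,U_k\ra+\la U_j,\nabla_VU_k\ra$ and $V(G^{-1})=-G^{-1}(VG)G^{-1}$. So the contraction of the square bracket is
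\[
V\Big(\sum_{j,k}G^{jk}H(U_j,U_k)\Big)=V(\Delta f).
\]
Moreover $\tr\Hess q_\lambda=\Delta q_\lambda=\rho$ outside $\Omega_\lambda$. Letting $\lambda\to\infty$, we get
\[
\sum_{j,k}G^{jk}\,\Rm(U_j,V,V,U_k)=\rho-|H|^2-\la\nabla f,\nabla\Delta f\ra\qquad\text{a.e.\ on }A.
\]
Applying \eqref{eq:ae} to $V$ and to the rational linear combinations of the $U_j$, we see that the left hand side is at least $(n-1)\kappa|\nabla f|^2$. The singular part of $\bd q$ is non-negative, and $|H|^2\geq(\Delta f)^2/n$. Hence
\[
\bd\frac{|\nabla f|^2}2\geq\Big(\frac{(\Delta f)^2}n+\la\nabla f,\nabla\Delta f\ra+(n-1)\kappa|\nabla f|^2\Big)\cH^n\qquad\forall f\in\Test.
\]
On an $\RCD(K,\infty)$ space this Bochner inequality is equivalent to $\RCD^*((n-1)\kappa,n)$ \cite{EKS,AMS}, and the latter is equivalent to $\RCD((n-1)\kappa,n)$ \cite{CM,Li}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:rem}]
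For $U,V\in\TestV$ the function $\xi:=\kappa|U\wedge V|^2$ is integrable. By Theorem \ref{thm:key}, condition \eqref{eq:ae} is equivalent to the distributional inequality in Theorem \ref{thm:oai}.

If \eqref{eq:ae} holds, Proposition \ref{prop:ric} provides the remaining hypothesis of Theorem \ref{thm:oai}, so $\X$ is an Alexandrov space with curvature at least $\kappa$. Conversely, if $\X$ is such a space, its dimension is $n$ because $\cH^n$ is non-zero and locally finite.Theorem \ref{thm:oai} then gives the distributional inequality, and hence \eqref{eq:ae}.

Under the assumptions of Corollary \ref{cor:rem}, condition \eqref{eq:ae} holds by Lemma \ref{le:smooth}.
\end{proof}

\section{Examples and variants}

\subsection{Curvature tensors that are not measures}

We use Theorem 1.1 of \cite{KK}, in the following form. Let $\mathcal U$ be an open convex cone in a finite dimensional space $\mathcal V$. Let $\mathcal W=-\mathcal W$ be a cone that spans $\mathcal V$ and meets $\mathcal U$. If $\Phi:\mathcal U\to\R$ is positively $1$-homogeneous and concave along every segment of $\mathcal U$ with direction in $\mathcal W$, then there is a linear function $\ell$ with $\Phi\leq\ell$ on $\mathcal U$.

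Let $\mathcal V$ be the space of algebraic curvature tensors on $\R^n$, and let $\mathcal U$ be the cone of those with positive Ricci tensor. The linearization of the curvature at the Euclidean metric is
\[
(Lh)_{ijkl}:=\tfrac12\big(\partial_i\partial_kh_{jl}+\partial_j\partial_lh_{ik}-\partial_i\partial_lh_{jk}-\partial_j\partial_kh_{il}\big).
\]
Let $B$ be the unit ball of $\R^n$. For $R\in\mathcal U$ put
\[
\Phi(R):=\sup\Big\{\frac1{|B|}\int_B|R+Lh|\,\d x\ :\ h\in C^\infty_c(B;{\rm Sym}^2\R^n),\ R+Lh\in\mathcal U\text{ everywhere}\Big\}.
\]

\begin{lemma}\label{le:phi}
If $n\geq4$, then $\Phi\equiv+\infty$.
\end{lemma}

\begin{proof}
Let $L(p)A$ be the tensor obtained from $Lh$ by replacing $\partial_i$ with $p_i$ and $h$ with $A$, and put
\[
\mathcal W:=\{L(p)A:\ p\in\R^n,\ A\in{\rm Sym}^2\R^n\}.
\]
Every element of $\mathcal V$ is $Lh$ for a quadratic polynomial $h$, so $\mathcal W$ spans $\mathcal V$. Also $L(e_1)(-{\rm Id})\in\mathcal U$. Clearly $\Phi$ is positively $1$-homogeneous and $\Phi(R)\geq|R|$.

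Let $R=tR_1+(1-t)R_2$, with $R_1,R_2\in\mathcal U$, $t\in(0,1)$ and $R_1-R_2=L(p)A\neq0$. We claim that
\begin{equation}\label{eq:conc}
\Phi(R)\geq t\Phi(R_1)+(1-t)\Phi(R_2).
\end{equation}
Choose a smooth periodic function $q$ with $-t\leq q''\leq1-t$, such that $q''$ equals $1-t$ and $-t$ on open sets filling proportions of a period close to $t$ and $1-t$ respectively. Choose $\zeta\in C^\infty_c(B;[0,1])$ equal to $1$ on most of $B$, and put
\[
h_0(x):=\zeta(x)\,s^2q(p\cdot x/s)\,A.
\]
Then $R+Lh_0=R+\zeta q''(p\cdot x/s)(R_1-R_2)$, up to an error that tends to $0$ uniformly as $s\downarrow0$ and vanishes in the interior of $\{\zeta=1\}$. For small $s$, this tensor lies in $\mathcal U$ everywhere. It equals $R_1$ and $R_2$ on open sets filling proportions of $B$ close to $t$ and $1-t$.

Fill most of the $i$-th of these sets with finitely many disjoint balls $B_r(y)$. In each ball add $r^2h_i((x-y)/r)$ to $h_0$, where $h_i$ is any competitor for $\Phi(R_i)$. The result is a competitor for $\Phi(R)$, and \eqref{eq:conc} follows.

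Any two points of $\mathcal U$ are joined by a polygonal path in $\mathcal U$ with sides parallel to elements of $\mathcal W$. Since $\mathcal U$ is open, \eqref{eq:conc} shows that $\Phi$ is either finite everywhere or infinite everywhere. In the first case, the theorem of \cite{KK} gives a linear function $\ell$ with $|R|\leq\ell(R)$ on $\mathcal U$. For $n\geq4$ there is a tensor $W\neq0$ in $\mathcal V$ with vanishing Ricci contraction. Then $R\pm\tau W\in\mathcal U$ for all $R\in\mathcal U$ and $\tau>0$, so
\[
2\tau|W|\leq|R+\tau W|+|R-\tau W|\leq2\ell(R).
\]
This is impossible for large $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Let $O\subset M$ be open and non-empty, and let $\Lambda,\delta>0$. We claim that $g$ can be changed on a compact subset of $O$, by less than $\delta$ in $C^1$, so that $\Ric>K$ still holds and $\int_O|\Rm|\,\d{\rm vol}>\Lambda$.

Fix $y\in O$ and normal coordinates centred at $y$. Let $R_y$ be $\Rm_g(y)$ minus the tensor of constant curvature $K/(n-1)$. Then $R_y\in\mathcal U$. By Lemma \ref{le:phi} there is a competitor $h$ for $\Phi(R_y)$ such that the average of $|\Rm_g(y)+Lh|$ over $B$ exceeds $4\Lambda/{\rm vol}_g(O)$. On $B_r(y)$, the metric $g+r^2h(x/r)$ differs from $g$ by $O(r)$ in $C^1$, and its curvature is
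\[
\Rm_g(y)+Lh(x/r)+O(r).
\]
So for all small $r$ it is $\delta$-close to $g$, it satisfies $\Ric>K$, and the integral of the norm of its curvature over $B_r(y)$ exceeds $3\Lambda\,{\rm vol}_g(B_r(y))/{\rm vol}_g(O)$. By Vitali's covering theorem, finitely many disjoint balls of this kind cover half of the volume of $O$. This proves the claim, and hence 1).

For 2), start from the round sphere and $K=0$. Take disjoint balls $O_j$ shrinking to a point $o$, and apply the claim in $O_j$ with $\Lambda=1$ and $\delta_j\downarrow0$ small. The metric $g_\infty$ containing all these changes is $C^1$, and it is smooth away from $o$. It is the $C^1$ limit of the smooth metrics containing finitely many of them. By stability it defines an $\RCD(0,n)$ space with measure $\cH^n$. Its curvature is not integrable in any neighbourhood of $o$.

A $C^1$ metric admits $C^1$ harmonic coordinates around $o$. Multiplying them by a test cut-off function, we get test functions whose gradients form a continuous frame near $o$. Sectional curvatures determine the curvature tensor by polarization. So there are constant linear combinations $U,V$ of these gradients for which $\Rm(U,V,V,U)$ is not integrable near $o$. By Lemma \ref{le:smooth}, no finite measure represents $\cR(U,V,V,U)$.
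\end{proof}

\subsection{The curvature operator}

Theorem \ref{thm:key} remains true if $\Rm(U,V,V,U)$ is replaced by
\[
\sum_{a,c}\Rm(U_a,V_a,V_c,U_c),
\]
for finitely many test vector fields $U_a,V_a$, and $\cR(U,V,V,U)$ by the corresponding sum. In other words, lower bounds on the curvature operator can also be checked almost everywhere.

The proof is the one given above, with $h$ the Gram matrix of all these fields and $f$ its trace. Only the algebra behind \eqref{eq:split} has to be checked. Label the entries of $k$ by pairs of fields. By \eqref{eq:koszul}, the second order part in \eqref{eq:R2} becomes, for $\Rm(U,V,Z,W)$,
\[
\tfrac12\big[\Hess k_{VZ}(U,W)+\Hess k_{UW}(V,Z)-\Hess k_{VW}(U,Z)-\Hess k_{UZ}(V,W)\big].
\]
For $k_{EF}=b_Eb_Ff_\lambda$, this equals $\frac12\Hess f_\lambda(b_VU-b_UV,\,b_ZW-b_WZ)$ up to terms converging in $L^1$. The sum over $a,c$ is therefore
\[
\tfrac12\Hess f_\lambda(T,T),\qquad T:=\sum_a\big(b_{V_a}U_a-b_{U_a}V_a\big),
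\]
and Proposition \ref{prop:sign} applies to it.

\end{document}
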